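\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,tikz-cd,hyperref}

\numberwithin{equation}{section}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bC}{\mathbf{C}}
\nc{\bA}{\mathbf{A}}
\nc{\bL}{\mathbf{L}}
\nc{\Ga}{\mathbf{G}_a}
\nc{\D}{\mathbf{D}}
\nc{\cO}{\mathcal{O}}
\nc{\cU}{\mathcal{U}}
\nc{\cJ}{\mathcal{J}}
\nc{\cR}{\mathcal{R}}
\nc{\cL}{\mathcal{L}}
\nc{\sA}{\mathscr{A}}
\nc{\sB}{\mathscr{B}}
\nc{\sC}{\mathscr{C}}
\nc{\sD}{\mathscr{D}}
\nc{\sE}{\mathscr{E}}
\nc{\sL}{\mathscr{L}}
\nc{\sM}{\mathscr{M}}
\nc{\sQ}{\mathscr{Q}}
\nc{\sT}{\mathscr{T}}
\nc{\sV}{\mathscr{V}}
\nc{\sW}{\mathscr{W}}
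\nc{\sX}{\mathscr{X}}
\nc{\sY}{\mathscr{Y}}
\nc{\sZ}{\mathscr{Z}}
\nc{\K}{\mathrm{K}}
\nc{\Ktop}{\K^{\mathrm{top}}}
\nc{\Kst}{\K^{\mathrm{st}}}
\nc{\Kcn}{\K^{\mathrm{cn}}}
\nc{\HP}{\on{HP}}
\nc{\HH}{\on{HH}}
\nc{\Perf}{\on{Perf}}
\nc{\Spec}{\on{Spec}}
\nc{\Mod}{\on{Mod}}
\nc{\Hom}{\on{Hom}}
\nc{\uHom}{\underline{\Hom}}
\nc{\Fib}{\on{Fib}}
\nc{\Cofib}{\on{Cofib}}
\nc{\Fil}{\on{Fil}}
\nc{\RG}{R\Gamma}
\nc{\id}{\mathrm{id}}

\title[The lattice property for stacks with affine stabilizers]{The lattice property for perfect complexes on stacks with affine stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that complexified topological K-theory agrees with periodic cyclic homology for perfect complexes on every derived Artin stack of finite type over $\bC$ with affine stabilizers. The stack may be singular, need not be a global quotient, and may have non-reductive stabilizers and an unbounded structure sheaf. An example in the appendix shows that the statement fails without the hypothesis on stabilizers.
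\end{abstract}

\maketitle
\setlength{\parindent}{0em}
\parskip 0.6em

Blanc \cite{Bla} attached to every $\bC$-linear stable $\infty$-category $\sC$ a topological K-theory spectrum, with a Chern character to periodic cyclic homology. Following Khan \cite{Kha}, we say that $\sC$ has the \emph{lattice property} if the resulting map
\[ \Ktop(\sC)\otimes\bC\to\HP(\sC) \]
is invertible. This is conjectured for all smooth and proper $\sC$ \cite[Conj.~1.7]{Bla}.

For perfect complexes on schemes of finite type the property is due to Blanc, and in the derived case to Konovalov \cite{Kon}. Halpern-Leistner and Pomerleano \cite{HLP} proved it for smooth Deligne--Mumford stacks and a class of smooth quotient stacks. Elmanto and Sosnilo \cite{ES} treated certain derived thickenings of these, and Tomasini \cite{Tom} obtained a version for smooth quasi-projective varieties modulo reductive groups. The closest earlier result is Khan's theorem \cite{Kha}, which allows arbitrary singularities. It requires the diagonal to be separated and the stabilizers to be \emph{nice}, that is, extensions of finite groups by diagonalizable ones. We remove the first condition and weaken the second to affineness.

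\begin{thmX}\label{thm:main}
Let $\sX$ be a quasi-separated derived algebraic stack of finite type over $\bC$ with affine stabilizers. Then $\Perf(\sX)$ has the lattice property.
\end{thmX}

All hypotheses concern only the classical truncation of $\sX$. The theorem applies to $[X/G]$ for any affine algebraic group $G$ acting on a quasi-separated derived algebraic space $X$ of finite type. This case contains the conjecture of Halpern-Leistner and Pomerleano recalled in \cite{Kha}. The theorem applies equally to stacks that have no such presentation, even locally.

As in \cite{Kha}, we reduce to smooth stacks by nil-invariance and descent for blow-ups. The results of \cite{BKRS,ES} used there rest on local presentations by affine schemes modulo reductive groups, which do not exist in our setting. We use instead the finiteness of cohomological dimension, due to Drinfeld and Gaitsgory \cite{DG}. Section~\ref{sec:gen} shows that perfect complexes generate the derived category. Sections~\ref{sec:nil} and~\ref{sec:blow} prove nil-invariance and descent. Section~\ref{sec:proof} treats smooth stacks by d\'evissage and concludes.

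In the appendix we show that the hypothesis on stabilizers cannot be dropped.

\begin{thmX}\label{thm:counter}
Let $A$ be a complex elliptic curve and $\bC[v]$ the free commutative dg algebra on a generator of homological degree $2$. Then $\Perf(BA\times\Spec\bC[v])$ does not have the lattice property.
\end{thmX}

This stack is derived. We do not know whether there is a classical counterexample.

\subsection*{Conventions}

Grading is homological, and $\Hom$ denotes mapping spectra. Outside the appendix, \emph{stack} means a derived $1$-stack as in Theorem~\ref{thm:main}. We write $\sX_{\le n}$ for its truncations, $\D(\sX)$ for quasi-coherent complexes, and $\D_\sZ(\sX)$ for those supported on a closed subset $\sZ$. By \cite[\S1.4, \S11]{DG}, direct image along any morphism of stacks has finite cohomological dimension, preserves colimits, and satisfies base change and the projection formula. In particular the compact objects of $\D(\sX)$ are the perfect complexes.

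A localizing invariant $E$ is evaluated on a compactly generated category through its compact objects, and $E(\sX):=E(\Perf(\sX))$. We write $E(\sA,\sB)$ for the fibre of $E(\sA)\to E(\sB)$, and similarly for algebras and stacks.

Recall from \cite{Bla} that $\Ktop$ is obtained by inverting the Bott element in $\Kst$. Here $\Kst(\sC)$ is the topological realization of the presheaf $T\mapsto\K(\sC\otimes\Perf(T))$ of nonconnective K-theory spectra on affine $\bC$-schemes of finite type. Realization preserves colimits and connectivity, inverts $\bA^1$-homotopy equivalences, and depends only on the restriction to smooth $T$ \cite[Thm.~3.18]{Bla}.

We have $\HP=\HH^{tS^1}$. In each weight $w>0$, $\HH(\bC[t])$ is an induced $S^1$-module. So $\HP$ is $\bA^1$-invariant, like $\Kst$ and $\Ktop$. For a dg category $\sB$ with a grading by nonnegative weights, the functor $\sB\to\sB[t]$, $b\mapsto bt^{|b|}$, then shows that these three invariants take the same values on $\sB$ as on its weight zero part. It also shows that $\HH(\sB)_w$ is a retract of an induced module for $w>0$, hence has vanishing Tate construction.

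\section{Compact generation}\label{sec:gen}

\begin{thm}\label{thm:gen}
For every closed subset $\sZ$ of a stack $\sX$, the category $\D_\sZ(\sX)$ is generated by the perfect complexes it contains.
\end{thm}

This is known for large classes of stacks \cite{BFN,HR}, and the general question is raised in \cite{DG}. We construct generators as direct images along unipotent gerbes. A related use of Chevalley--Eilenberg complexes, for deformations of schemes, appears in \cite{LV}.

\subsection{Descendability}

A module over a connective ring $R$ has \emph{weight $\le a$} if it is obtained from modules $R^{\oplus I}[j]$, $j\le a$, by finitely many extensions and retracts. If $N$ has weight $\le a$ and $M$ is $b$-connective, then $\Hom(N,M)$ is $(b-a)$-connective. A $b$-connective module of weight $\le a$ has a skeletal filtration with graded pieces $P_j[j]$, where $b\le j\le a$ and $P_j$ is projective.

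Let $p:U\to\sX$ be a smooth surjection with $U$ affine. Put $\cU=p_*\cO_U$ and $\cJ=\Fib(\cO\to\cU)$. The module $p^*\cU^{\otimes k}$ is the cohomology of a quasi-compact quasi-separated algebraic space smooth over $U$. It is therefore obtained by finite limits from countably presented flat modules, and has weight $\le1$ by Lazard's theorem. Since $p^*\cJ[1]$ is a retract of $p^*\cU$, the module $p^*\cJ^{\otimes k}$ has weight $\le1-k$.

\begin{lem}\label{lem:desc}
The map $\cJ^{\otimes k}\to\cO$ is null for $k\gg0$, and $\D(\sX)$ is dualizable.
\end{lem}

\begin{proof}
Let $N$ be the restriction of $\cJ^{\otimes k}$ to $\sX_{\le0}$, and let $M$ be a quasi-coherent sheaf there. The complex $N$ is bounded with countably generated homotopy sheaves. It is thus the colimit of a sequence of coherent complexes $N_i$, uniformly bounded above. Over $U_{\le0}$ it is also a retract of a cell complex with cells in dimensions $\le1-k$. Maps out of a coherent complex commute with filtered colimits that are uniformly bounded above. Hence for $j\gg i$ the map $N_i\to N_j$ factors over $U_{\le0}$ through a finite cell complex with cells in dimensions $\le1-k$.

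The tower of sheaves $\pi_t\uHom(N_i,M)$ is therefore pro-zero for $t<k-1$. If $\sX$ has cohomological dimension $d$, then $\pi_t\Hom(N_i,M)$ is pro-zero for $t<k-1-d$, and $\Hom(N,M)$ is $(k-2-d)$-connective. The Postnikov tower of $\cO$ now gives $\pi_0\Hom(\cJ^{\otimes k},\cO)=0$ for $k\ge d+4$.

Thus $\cU$ is descendable in the sense of \cite[\S3]{Mat}. So for every presentable $\bC$-linear $\sC$, the category $\D(\sX)\otimes\sC$ is the totalization of $\Mod_{\cU^{\otimes\bullet+1}}\otimes\sC$. Since $\Mod_\cU=\D(U)$, these module categories are compactly generated, and $\D(\sX)\otimes-$ commutes with limits. Hence $\D(\sX)\otimes\D(\sY)\simeq\D(\sX\times\sY)$ for all $\sY$. By base change, $\Delta_*\cO$ and $\RG\circ\Delta^*$ exhibit $\D(\sX)$ as self-dual.
\end{proof}

\subsection{Elementary strata}

Call a group scheme \emph{split unipotent} if it is an iterated extension of copies of $\Ga$. Call a stack $\sZ$ \emph{elementary} if it is a gerbe over a smooth connected affine scheme $S_0$ and the following hold.
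\begin{enumerate}
\item There is a finite \'etale cover $S\to S_0$, with $\cO(S)$ free over $\cO(S_0)$, such that $\sZ\times_{S_0}S\simeq B_SG$ with $G=L_S\ltimes N$. Here $L$ is a possibly disconnected reductive $\bC$-group, $N$ is split unipotent, and the modules $H^j(N,\cO_S)$ are locally free.
\item There are an affine algebraic $\bC$-group $H$ and a surjection $H_S\to G$ with split unipotent kernel.
\end{enumerate}

\begin{lem}\label{lem:elem}
Every nonempty reduced stack has an elementary open substack.
\end{lem}

\begin{proof}
Some nonempty open substack is a gerbe \cite[Tag 06RC]{SP}, over a base $S_0$ that we may take smooth, connected and affine. Over an algebraic closure $K$ of $\bC(S_0)$ the gerbe is neutral, and its group has a Levi decomposition. The Levi factor has the form $L_K$, because the classification of reductive groups does not depend on the algebraically closed field of characteristic zero (see \cite{GV} for disconnected groups). The Lie algebra of the unipotent radical is $V\otimes K$ for some representation $V$ of $L$, and is nilpotent of some class $c$. Let $H$ be the semidirect product of $L$ with the unipotent group whose Lie algebra is free nilpotent of class $c$ on $V$. All these data spread out over a finite \'etale cover of a small enough open subset of $S_0$.
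\end{proof}

An elementary stack is smooth with affine diagonal. The morphism $S\times BH\to\sZ$ is smooth and surjective. Its direct image preserves coherent complexes, since the cohomology of $\Ga$ with coefficients in $M$ is computed by a complex $M\to M$. These properties persist if we \emph{enlarge} $H$, by which we mean replacing it by an extension of $H$ by a vector group, possibly several times.

\begin{lem}\label{lem:kill}
If $M\in\D(BH)$ is $2$-connective, then any map $\cO\to M$ becomes null after enlarging $H$.
\end{lem}

\begin{proof}
Represent the map by a chain map from a resolution $C_\bullet$ of the trivial representation to a complex in degrees $\ge2$. It factors through the brutal quotient $C_{\ge2}\simeq V[2]$, where $V$ is a representation. Since $\cO$ is compact, we may replace $V$ by a finite-dimensional subrepresentation. The class in $H^2(H,V)$ defines an extension of $H$ by $V$, on which it vanishes.
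\end{proof}

\subsection{Models}

A \emph{model} over a stack $\sT$ is an affine quasi-smooth morphism $\sW=[W/H]\to\sT\times BH$ over $BH$, with $W$ an affine derived scheme.

\begin{lem}\label{lem:model}
Let $\sX$ be classical, and let $\sZ\subseteq\sX$ be an elementary closed substack with locally free conormal sheaf. After enlarging $H$, the morphism $S\times BH\to\sX$ extends to a model over $\sX$ with $W_{\le0}=S$.
\end{lem}

\begin{proof}
The complex $P=\tau_{\le1}\bL_{S/\sX}$ is perfect of Tor-amplitude $[0,1]$, since its homotopy sheaves are $\Omega_{S/\sZ}$ and the pullback of the conormal sheaf. Starting from $W_0=S$, we construct $n$-truncated affine $H$-schemes $W_n$ with maps $[W_n/H]\to\sX$, such that $L_n=\bL_{W_n/\sX}|_S$ satisfies $\tau_{\le n+1}L_n\simeq P$.

Given $W_n$, put $M=\pi_{n+2}L_n$. By Lemma~\ref{lem:kill}, the equivariant $k$-invariant $P\to M[n+3]$ vanishes after enlarging $H$. So there is an equivariant map $L_n\to M[n+2]$ inducing the identity on $\pi_{n+2}$. It defines an equivariant square-zero extension $W_{n+1}$ of $W_n$ over $\sX$, with ideal $M[n+1]$. By the connectivity estimate of \cite[\S7.4.3]{HA}, the complex $C=\bL_{W_n/W_{n+1}}|_S$ agrees in degrees $\le n+3$ with $\cO_S\otimes_{\cO(W_{n+1})}M[n+2]$. The fibre of $\cO(W_{n+1})\to\cO_S$ is $1$-connective, so $\tau_{\le n+3}C\simeq M[n+2]$. The triangle $L_{n+1}\to L_n\to C$ gives $\tau_{\le n+2}L_{n+1}\simeq P$.

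Forget the actions and put $W=\Spec\varprojlim\cO(W_n)$. It maps to $\sX$, and $\bL_{W/\sX}|_S\simeq P$. So $W\to\sX$ is quasi-smooth, and it is affine because $S\to\sZ$ is. As $\sX$ is classical, $\cO_W$ is bounded. Hence $W=W_n$ for some $n$, a stage reached after finitely many enlargements.
\end{proof}

Let $\sT\to\sT'$ be a square-zero extension with connective ideal $J$, and let $\sW$ be a model over $\sT$ with relative cotangent complex $\bL$. By \cite[\S7.4.2]{HA} and descent, the space of lifts of $\sW$ to $\sT'$ is the space of nullhomotopies of a natural map
\begin{equation}\label{eq:obs}
\cO_\sW\to\bL^\vee\otimes J|_\sW[2].
\end{equation}
Here $W$ is affine and $\bL^\vee$ is $(-1)$-connective. Lemma~\ref{lem:kill} therefore gives:

\begin{lem}\label{lem:lift}
If $J$ is $1$-connective, every model over $\sT$ lifts to $\sT'$ after enlarging $H$.\qed
\end{lem}

We may enlarge $H$ only finitely often, so this does not let us climb an infinite Postnikov tower. The next proof replaces most of that tower by a finite Hodge filtration.

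\begin{prop}\label{prop:local}
For every nonempty closed subset $\sZ$ of a stack $\sX$, there is an open $\sV\subseteq\sX$ meeting $\sZ$ such that $\D_{\sZ\cap\sV}(\sV)$ is generated by perfect complexes.
\end{prop}

\begin{proof}
Give $\sZ$ its reduced structure. After shrinking $\sX$, it is elementary and its conormal sheaf in $\sX_{\le0}$ is locally free. Choose $p:U\to\sX$ as above, of relative dimension $\le e$. Let $\cR$ be the relative de Rham cohomology of $p$. This is a commutative algebra in $\D(\sX)$, with a Hodge filtration whose graded pieces are $p_*\Omega^q_{U/\sX}[-q]$ for $0\le q\le e$. Its formation commutes with base change, and $\cR|_\sZ$ is perfect on a dense open subset \cite[Thm.~III.5.1]{Har}. Invert a suitable function on $S_0$ and a lift of it on $U$, and remove its zero locus in $\sZ$ from $\sX$. Then $\cR|_\sZ$ is perfect, $U$ is still affine, and the image of $p$ still contains $\sZ$. Let $d$ be the cohomological dimension of $p$, and put $n=d+e+1$.

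We enlarge $H$ finitely many times below without further mention. By Lemmas~\ref{lem:model} and~\ref{lem:lift} there is a model $\sW$ over $\sX_{\le1}$ with $W_{\le0}=S$.

\emph{Step 1: the restriction of $\sW$ to $U_{\le1}$ lifts to a model $\sW_U$ over $U$.}
Choose $U\to U'$, inducing an isomorphism of classical truncations, with $\cO(U')$ the Koszul algebra on finitely many elements of a polynomial ring. Lift $\sW|_{U_{\le0}}$ to $U'_{\le1}$. The pullback of this lift to $U_{\le1}$ differs from $\sW|_{U_{\le1}}$ by a section of $\bL^\vee\otimes\pi_1\cO_U[2]$. That section comes from a finitely generated submodule of $\pi_1\cO_U$. After adjoining finitely many exterior variables to $\cO(U')$, it comes from $\pi_1\cO_{U'}$, and we can correct the lift so that the difference vanishes. Since $\cO(U')$ is bounded, finitely many applications of Lemma~\ref{lem:lift} lift the model to $U'$. Pull it back to $U$.

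\emph{Step 2: $\sW$ lifts to $\sX_{\le n}$ compatibly with $\sW_U$.}
Suppose this is done over $\sX_{\le m}$ with $m\ge1$, and let $J=\pi_{m+1}\cO_\sX[m+1]$. The model $\sW_U$ provides a nullhomotopy of the image of \eqref{eq:obs} in $\bL^\vee\otimes\cU\otimes J[2]$. The obstruction to a compatible lift is thus a section of $\bL^\vee\otimes\cJ\otimes J[2]$ on $\sW$. Since $W\times_\sX U$ is affine, $\cJ|_\sW$ is $(-1)$-connective. So the obstruction is a section of an $(m+1)$-connective complex, and Lemma~\ref{lem:kill} applies.

\emph{Step 3: the Hodge tower.}
For $1\le q\le e+1$, define commutative algebras in $\D(\sX)$ by
\[ A_q=\tau_{\le n}\cO\times_{\tau_{\le n}\cO\otimes(\cR/\Fil^q)}\cR/\Fil^q. \]
By the choice of $n$ they are connective, with $\pi_0A_q=\pi_0\cO$.

The algebra $A_1$ is the limit, along increasingly connective maps, of the algebras
\[ A_{1,m}=\tau_{\le n}\cO\times_{p_*\cO_{U_{\le n}}}p_*\cO_{U_{\le m}}\qquad(m\ge n). \]
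If $J$ is the ideal of $U_{\le m}$ in $U_{\le m+1}$, then $A_{1,m+1}\to A_{1,m}$ is the induced square-zero extension by $p_*J$. By base change, pullback along $U_{\le m}\to\Spec_\sX A_{1,m}$ identifies the two obstruction problems \eqref{eq:obs}, and hence the two spaces of lifts. Thus $\sW_U$ determines compatible lifts of $\sW$ to all the $A_{1,m}$, with no enlargement of $H$. Their limit is a lift to $A_1$.

As for any filtered commutative algebra, $\cR/\Fil^{q+1}\to\cR/\Fil^q$ is a square-zero extension for $q\ge1$; the derivation is the projection of the filtered relative cotangent complex to its lowest weight. The construction of $A_q$ from $\cR/\Fil^q$ preserves pullbacks and trivial square-zero extensions. So $A_{q+1}\to A_q$ is a square-zero extension by $p_*(\tau_{>n}\cO_U\otimes\Omega^q_{U/\sX})[-q]$, which is $1$-connective. After $e$ applications of Lemma~\ref{lem:lift} we obtain a model $\sW$ over $\sT=\Spec_\sX A$, where $A=A_{e+1}$. Note that there is a map of algebras $A\to\cR$.

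\emph{Step 4: generators on $\sT$.}
Let $\pi:\sW\to\sT$ be the projection. For a finite-dimensional representation $V$ of $H$, put $P_V=\pi_*(V\otimes\cO_\sW)$. The restriction of $P_V$ to $\sT_{\le0}=\sX_{\le0}$ is coherent, because direct image along $S\times BH\to\sZ$ preserves coherence. It has finite Tor-amplitude by the projection formula, because $\pi$ does. Since $P_V$ is bounded below, it follows that $P_V$ is perfect.

Suppose $M\in\D_\sZ(\sT)$ satisfies $\RG(P_V\otimes M)=0$ for all $V$. Then $M|_W=0$. Smooth-locally, $W$ is the derived zero locus of finitely many functions on a smooth $\sT$-scheme $W'$ whose relative dimension is the rank of $\Omega_{S/\sZ}$. For dimension reasons $S$ is open in the preimage of $\sZ$ in $W'$, so we may assume that they coincide. Then $M|_{W'}$ is supported on the zero locus and is killed by tensoring with the Koszul complex, so it vanishes. Hence $M=0$.

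\emph{Step 5: generators on $\sX$.}
Put $Q_V=P_V\otimes_A\cR\in\D_\sZ(\sX)$. On an affine chart of $\sX$, let $K$ be a Koszul algebra with support $\sZ$. There $P_V$ lies in the thick subcategory generated by $A\otimes K$, so $Q_V$ lies in the one generated by $\cR\otimes K$. The $K$-module $\cR\otimes K$ is bounded below and its restriction to $\sZ$ is perfect. It is therefore perfect over $K$, hence over $\cO$. So $Q_V$ is perfect.

If $M\in\D_\sZ(\sX)$ is right orthogonal to all $Q_V^\vee$, then $\cR\otimes M=0$ by Step~4. Since $\cU$ is an $\cR$-algebra, $p_*p^*M=0$. Thus $p^*M=0$ and $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
We use noetherian induction on $\sZ$ and an observation of Efimov \cite[\S3]{Efi} on extensions of compactly generated categories. Take $\sV$ as in Proposition~\ref{prop:local}, and put $\sC=\D_\sZ(\sX)$ and $\sA=\D_{\sZ\smallsetminus\sV}(\sX)$. Both $\sA$ and $\sC/\sA=\D_{\sZ\cap\sV}(\sV)$ are generated by perfect complexes. The category $\sC$ is a retract of $\D(\sX)$, hence dualizable. So it embeds fully faithfully in a compactly generated category $\sB$, by a functor with a colimit-preserving right adjoint. The same then holds for $\sC/\sA\to\sB/\sA$. If $x\in\sC/\sA$ is compact, the Thomason--Neeman theorem lifts $x\oplus x[1]$ to a compact object $y$ of $\sB$. The object $y$ lies in $\sC$, since its image lies in $\sC/\sA$. It is compact in $\D(\sX)$, hence perfect. These objects together with $\sA$ generate $\sC$.
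\end{proof}

\section{Nil-invariance}\label{sec:nil}

Fix a stack $\sX$ and a smooth surjection $p:U\to\sX$ with $U$ affine. An \emph{algebra} is a connective $\mathbf{E}_1$-algebra $A$ in $\D(\sX)$. By Theorem~\ref{thm:gen} its module category is compactly generated. We write $\Perf(A)$ for the compact modules and $E(A)$ for $E(\Perf(A))$.

\begin{thm}\label{thm:nil}
Let $E$ be $\Ktop$ or $\HP$. If a map of algebras $A\to B$ is surjective on $\pi_0$ with nilpotent kernel, then $E(A)\to E(B)$ is invertible.
\end{thm}

It suffices to treat square-zero extensions with connective ideal, and the maps $A\to\pi_0A$. Recall that the steps of a Postnikov tower are square-zero extensions \cite[\S7.4.1]{HA}.

\subsection{Periodic cyclic homology}

We adapt Goodwillie's argument \cite{Goo}. By the self-duality in Lemma~\ref{lem:desc}, the Hochschild homology of $\Perf(\sX)$ with coefficients in the functor $M\otimes-$ is
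\begin{equation}\label{eq:trace}
\on{tr}(M)=\RG(\sX,M\otimes\Delta^*\Delta_*\cO).
\end{equation}
There is thus a constant $d$ such that $\on{tr}(M)$ is $(-d)$-connective for all connective $M$. The bar resolution relative to $\Perf(\sX)$ gives $\HH(A)\simeq|\on{tr}(A^{\otimes\bullet+1})|$. So the maps $\HH(A)\to\HH(\tau_{\le n}A)$ are increasingly connective. The Tate construction commutes with limits of such towers, so only square-zero extensions remain.

Let $A\to B$ be one, with connective ideal $I$. Filter $A$ by $\Fil^1=I$ and $\Fil^2=0$. This induces an $S^1$-equivariant filtration of $\HH(A)$, with $\Fil^1=\HH(A,B)$ and graded pieces $\HH(B\oplus I)_w$. For $w>0$ these have vanishing Tate construction. Since $\Fil^w(A^{\otimes k})=0$ for $k<w$, the complex $\Fil^w\HH(A)$ is $(w-1-d)$-connective. Hence $\HP(A,B)\simeq\varprojlim_w(\Fil^1/\Fil^w)^{tS^1}=0$. This proves Theorem~\ref{thm:nil} for $\HP$.

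\subsection{Pullback squares}

The following construction is due to Land and Tamme \cite{LT}. Consider a commutative square of compactly generated categories
\[\begin{tikzcd}
\sA\ar{r}\ar{d}&\sB\ar{d}{b}\\
\sC\ar{r}{c}&\sD
\end{tikzcd}\]
whose functors preserve colimits and compact objects. Assume that $\sA\to\sB\times_\sD\sC$ is fully faithful. Let $\sL$ be the category of triples $(y\in\sC,\ x\in\sB,\ cy\to bx)$. It is compactly generated by the triples with $x$ and $y$ compact, and it contains $\sA$. Put $\sQ=\sL/\sA$, which we identify with the right orthogonal of $\sA$. The functors $x\mapsto(0,x)$ and $(y,x)\mapsto\Cofib(cy\to bx)$ factor $b$ as $\sB\to\sQ\to\sD$. Since $\sL/\sB=\sC$, every localizing invariant satisfies
\begin{equation}\label{eq:LT}
E(\sA,\sC)\simeq E(\sA)\times_{E(\sL)}E(\sB)\simeq E(\sB,\sQ),
\end{equation}
naturally in the square.

\begin{lem}\label{lem:odot}
Let $A=B\times_DC$ be a pullback of algebras, with $I=\Fib(A\to C)$ connective. Then $B\to D$ factors through an algebra $Q$ such that $E(A,C)\simeq E(B,Q)$ and
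\[ \Fib(Q\to D)\simeq\Cofib(A\to B)\otimes_AI[1]. \]
\end{lem}

\begin{proof}
Apply \eqref{eq:LT} to the module categories. The category $\sQ$ is $\D(\sX)$-linear and is generated over $\D(\sX)$ by the image of $(0,B)$. So it is the category of modules over the internal endomorphism algebra $Q$ of that object. The right adjoint of $\sA\to\sL$ sends $(0,B)$ to $I$. Hence $Q\simeq\Cofib(B\otimes_AI\to B)$. The map to $D\simeq\Cofib(I\to B)$ is induced by the action $B\otimes_AI\to I$, which has a section with cofibre $\Cofib(A\to B)\otimes_AI$.
\end{proof}

\subsection{A connectivity estimate}

In this subsection, constants depend only on $\sX$ and $p$. An $A$-module $M$ has \emph{weight $\le a$} if the $p^*A$-module $p^*M$ does. Let $\sM(A)\supseteq\Perf(A)$ be the stable category of modules of finite weight, regarded as small in a larger universe.

\begin{lem}\label{lem:weights}
There is a constant $c\ge0$ such that the following hold for every algebra $A$.
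\begin{enumerate}
\item If $N$ has weight $\le a$ and $M$ is $b$-connective, then $\uHom_A(N,M)\in\D(\sX)$ is $(b-a-c)$-connective.
\item For $M\in\sM(A)$ and $t\in\mathbf{Z}$ there is a triangle $N\to M\to Q$ with $N$ of weight $\le t+c$ and $Q$ $(t+1)$-connective.
\item A $(-b)$-connective module of weight $\le b$ is obtained by extensions and retracts from the modules $(A\otimes\cU)^{\oplus I}[j]$ with $|j|\le b+c$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $k$ as in Lemma~\ref{lem:desc}. Every module $M$ is a retract of an iterated extension of the $k$ modules $p_*p^*(\cJ^{\otimes i}\otimes M)$, $0\le i<k$. Then (i) follows by adjunction, and (iii) follows from the skeletal filtrations over $U$.

For a module $p_*M'$ with $M'$ of finite weight, (ii) follows by applying $p_*$ to a skeleton of $M'$, since $A\otimes\cU$ has weight $\le1$. Suppose next that (ii) holds, for all $t$, for the outer terms of a triangle $M'\to M\to M''$. Decompose $M''$ at $t$ and $M'$ at $t'\ge t$. By (i), the map $N''[-1]\to M'\to Q'$ is null once $t'-t$ exceeds a constant. Then $N=\Cofib(N''[-1]\to N')$ maps to $M$, with cofibre an extension of $Q''$ by $Q'$. So (ii) holds for $M$ with a larger constant. Finally, a retract of $M$ is the cofibre of an endomorphism of a countable sum of copies of $M$, so retracts cost one more extension. The total number of extensions needed is at most $k$.
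\end{proof}

\begin{prop}\label{prop:conn}
There is a constant $c'$ such that, if a map of algebras $A\to B$ has $n$-connective fibre with $n\ge c'$, then $\K(A,B)$ is $(n-c')$-connective.
\end{prop}

\begin{proof}
Let $\sC=\sC(A)$ be the idempotent completion of $\sM(A)/\Perf(A)$. The Eilenberg swindle gives $\K(\sC)\simeq\K(A)[1]$. For $N,M\in\sM(A)$, the formula for mapping spectra in a Verdier quotient reads
\begin{equation}\label{eq:calk}
\Hom_\sC(N,M)\simeq\RG\Cofib\bigl(\uHom_A(N,A)\otimes_AM\to\uHom_A(N,M)\bigr).
\end{equation}
Let $\sC_{\le a}$ and $\sC_{\ge a}$ be the closures under extensions and retracts of the modules of weight $\le a$ and of the $a$-connective modules. Put $\sC_{[a,b]}=\sC_{\ge a}\cap\sC_{\le b}$; these subcategories exhaust $\sC$. By \eqref{eq:calk} and Lemma~\ref{lem:weights}(i), all maps from $\sC_{\le a}$ to $\sC_{\ge b}$ are null once $b-a$ exceeds a constant.

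Every $x\in\sC$ fits in a triangle $N\to x\to Q$ with $N\in\sC_{\le c}$ and $Q\in\sC_{\ge1}$. Indeed, $x\oplus x[2r+1]$ comes from $\sM(A)$, so it has such a decomposition. For $r\gg0$ the component $N\to x[2r+1]$ is null, so $\Cofib(N\to x)$ is a retract of an object of $\sC_{\ge1}$.

We use the resolution theorem for exact $\infty$-categories \cite[\S1]{Sau}. It says that an extension-closed subcategory $\sE'\subseteq\sE$ has the same connective K-theory as $\sE$ under two conditions: every $z\in\sE$ fits in an exact sequence $x\to y\to z$ with $y\in\sE'$, and in every such sequence $x\in\sE'$. For $\sC_{[0,b]}\subseteq\sC_{[0,b+1]}$ with $b\ge c$, the triangles just constructed give the first condition. The second holds because $x$ is an extension of $y$ by $z[-1]$. Thus $\Kcn(\sC_{[0,c]})\simeq\Kcn(\sC_{\ge0})$. By additivity, suspension acts by $-1$ on $\Kcn(\sC_{\ge0})$. Taking the union of the $\sC_{\ge-r}$ we get
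\begin{equation}\label{eq:res}
\Kcn(\sC_{[0,c]})\simeq\Kcn(\sC).
\end{equation}

Let $\sE_b(A)\subseteq\sC$ be the closure under extensions and retracts of the objects $(A\otimes\cU)^{\oplus I}[j]$ with $|j|\le b$. We claim that $\sC_{[0,c]}\subseteq\sE_b(A)$ for a constant $b$. An object $x\in\sC_{[0,c]}$ is a retract of some $M\in\sM(A)$. Decompose $M$ as $N\to M\to Q$ at a large constant $t$. The map $x\to Q$ is null, so $x$ is a retract of $N$. Now decompose $N$ as $N'\to N\to Q'$ at a very negative constant $t'$. The map $N'\to x$ is null, so $x$ is a retract of $Q'$. Lemma~\ref{lem:weights}(iii), applied to $Q'$, proves the claim. By \eqref{eq:res}, $\Kcn(\sC(A))$ is a retract of $\Kcn(\sE_b(A))$, naturally in $A$.

Let $I$ be the fibre of $A\to B$. On mapping spectra, the fibre of $\sC(A)\to\sC(B)$ is
\[ \RG\Cofib\bigl(\uHom_A(N,I)\otimes_AM\to\uHom_A(N,I\otimes_AM)\bigr). \]
By Lemma~\ref{lem:weights}(i), the fibre is $(n-c'')$-connective for all pairs of objects of $\sE_{b+1}(A)$, where $c''$ is a constant. Once $n>c''+1$, extensions and idempotents lift, so $\sE_b(A)\to\sE_b(B)$ is essentially surjective. Moreover, a morphism of $\sE_b(A)$ has cofibre in $\sE_b(A)$ if its image has cofibre in $\sE_b(B)$. The induced map is therefore $(n-c'')$-connected on each space of the $S_\bullet$-construction. Passing to the retract, we find a constant $c'$ such that $\K_i(A)\to\K_i(B)$ is bijective for $0\le i\le n-c'$. The same holds for Laurent polynomial algebras over $A$ and $B$, so Bass's fundamental theorem gives bijectivity for $i<0$.
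\end{proof}

\subsection{Topological K-theory}

Let $P(n,r)$ be the statement that $\Kst(A,B)$ is $r$-connective whenever $A\to B$ has $n$-connective fibre. Proposition~\ref{prop:conn}, applied to the maps $A\otimes\cO(T)\to B\otimes\cO(T)$, gives $P(n,n-c')$ for $n\ge c'$.

Let $A=B\times_{B\oplus I[1]}B$ be a square-zero extension with $I$ $m$-connective, $m\ge0$. Lemma~\ref{lem:odot} factors the zero section as $B\to Q\to B\oplus I[1]$, where the second map has $(2m+2)$-connective fibre. The composite is invertible on $\Kst$ by $\bA^1$-invariance. Hence
\begin{equation}\label{eq:double}
\Kst(A,B)\simeq\Kst(Q,B\oplus I[1])[-1].
\end{equation}

Let $n\ge1$ and assume $P(2n+2,r+2)$. Factor $A\to\tau_{<n}A$ through $\tau_{<2n+2}A$, and apply \eqref{eq:double} to the finitely many remaining Postnikov steps. This shows that $\Kst(A,\tau_{<n}A)$ is $(r+1)$-connective for every $A$. A map with $n$-connective fibre is invertible on $\tau_{<n}$, so $P(n,r)$ holds.

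Iterating $j$ times gives $P(1,\,3\cdot2^j-2-c'-2j)$ for all large $j$. Thus $\Kst$ inverts every map with $1$-connective fibre. By \eqref{eq:double} with $m=0$, it also inverts square-zero extensions with connective ideal. This completes the proof of Theorem~\ref{thm:nil}.\qed

\begin{cor}\label{cor:double}
Let $\sZ\subseteq\sY$ be a closed immersion of classical stacks, and let $\sY^+=\sY\sqcup_\sZ\sY$. For $E=\Ktop$ or $\HP$ there is an isomorphism $E(\sY^+,\sY)\simeq E(\sY,\sZ)$, natural in the pair.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:odot} to $\cO_\sY\times_{\cO_\sZ}\cO_\sY$, and Theorem~\ref{thm:nil} to $Q\to\cO_\sZ$.
\end{proof}

\section{Descent for blow-ups}\label{sec:blow}

The centre of a blow-up need not be cut out by a section of a vector bundle, so derived blow-ups are not available. We use smoothness of the blow-up instead.

\begin{thm}\label{thm:blow}
Let $f:\sX'\to\sX$ be the blow-up of a classical stack in a closed substack $\sZ$, with exceptional divisor $D$. If $\sX'$ is smooth, then $E(\sX,\sZ)\to E(\sX',D)$ is invertible for $E=\Ktop$ and $E=\HP$.
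\end{thm}

\begin{proof}
\emph{Step 1.}
Put $\sB=\D(\sX')$. Let $T$ be a $\bC$-linear colimit-preserving endofunctor of $\sB$ with a map $T\to\id$. Let $\sB/T$ be the category of objects $x\in\sB$ equipped with a nullhomotopy of $Tx\to x$. The forgetful functor is conservative and preserves limits and colimits. So $\sB/T$ is compactly generated, and the left adjoint $\sB\to\sB/T$ preserves compact objects. Put $\Phi(T)=E(\sB,\sB/T)$.

A map $\alpha:T\to T'$ over $\id$ gives a restriction functor $\sB/T'\to\sB/T$, whose left adjoint induces $\Phi(T)\to\Phi(T')$. Up to homotopy this does not depend on $\alpha$. Indeed, two choices are the specializations at $t=0,1$ of the map $\alpha_0+t(\alpha_1-\alpha_0)$ over the identity of $\sB[t]$, and $E$ is $\bA^1$-invariant.

\emph{Step 2.}
Let $I$ be the ideal of $\sZ$. For $n\gg0$, Serre's theorems identify the derived direct image $f_*\cO(-nD)$ with $I^n$. We use this as in the gluing construction of \cite{KL}. Let $g:\sX'\to\sY$ be either $f$ or the identity. Let $\sY_n\subseteq\sY$ be defined by the ideal $g_*\cO(-nD)$, and put $\sY^+=\sY\sqcup_{\sY_n}\sY$. Consider the square
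\[\begin{tikzcd}
\D(\sY^+)\ar{r}\ar{d}&\D(\sX')\ar{d}\\
\D(\sY)\ar{r}&\D(nD),
\end{tikzcd}\]
where the top and left functors pass through different copies of $\sY$. We have $\cO_{\sY^+}\simeq\cO_\sY\times_{g_*\cO_{nD}}g_*\cO_{\sX'}$. By the projection formula, the square satisfies the full faithfulness assumption of \eqref{eq:LT}.

The category $\sQ$ consists of the triples for which $y\oplus g_*x\to g_*(x|_{nD})$ is invertible. Such a triple amounts to an object $x$ with a splitting of the triangle
\[ g_*x\to g_*(x|_{nD})\to g_*(x(-nD))[1], \]
that is, with a nullhomotopy of $g^*g_*(x(-nD))\to x$. Set
\[ T_n(x)=f^*f_*(x(-nD)),\qquad T'_n(x)=x(-nD). \]
Then $\sQ$ is $\sB/T_n$ or $\sB/T'_n$ in the two cases. By \eqref{eq:LT}, Corollary~\ref{cor:double} and Theorem~\ref{thm:nil},
\[ \Phi(T_n)\simeq E(\sX,\sZ),\qquad\Phi(T'_n)\simeq E(\sX',D). \]
The squares are functorial in $n$ and $g$. The right adjoints of the induced functors on $\sQ$ are the restrictions along $T_m\to T_n$, $T'_m\to T'_n$ (for $m\ge n$) and $T_n\to T'_n$. So the first two maps are invertible on $\Phi$, and the third induces the map in the statement.

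\emph{Step 3.}
We claim that $T'_m\to T'_n$ lifts to $T_n$ for $m\gg n$. Let $\sW=\sX'\times_\sX\sX'$ be the derived fibre product, with diagonal $\delta$ and projection $q:\sW\to\sX'\times\sX'$. Let $\cL$ be the pullback of $\cO(D)$ from the first factor, with canonical section $s$. The map $T_n\to T'_n$ is given by the map of kernels $q_*\cO_\sW\otimes\cL^{-n}\to\Delta_*\cO\otimes\cL^{-n}$. Put $C=\Cofib(\cO_\sW\to\delta_*\cO)$. It suffices to show that the composite
\begin{equation}\label{eq:kernel}
\Delta_*\cO\to q_*C\xrightarrow{s^r}q_*(C\otimes\cL^r)
\end{equation}
is null for some $r$, since we can then take $m=n+r$.

As $\sX'\times\sX'$ is smooth, $\Delta_*\cO$ has finite weight. By Lemma~\ref{lem:weights}(i) there is $b$ such that every map $\Delta_*\cO\to q_*N$ with $N$ $b$-connective is null. The homotopy sheaves of $C$ are coherent and vanish where $s$ is invertible. So $s^r$ is null on the bounded complex $\tau_{<b}C$ for large $r$. Then \eqref{eq:kernel} factors through $q_*(\tau_{\ge b}C\otimes\cL^r)$, and is null.

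We now have maps $\Phi(T_m)\to\Phi(T'_m)\to\Phi(T_n)\to\Phi(T'_n)$. By Steps~1 and~2, both composites of two consecutive maps are invertible. Hence all three maps are invertible.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Write $F$ for the localizing invariant $\Fib(\Ktop\otimes\bC\to\HP)$. We first prove a d\'evissage statement. For d\'evissage of $\HP$ on schemes and algebraic spaces, see \cite[App.~A]{Kha} and the work of Preygel and of Brown and Walker cited there.

\begin{prop}\label{prop:dev}
Both $\Ktop$ and $\HP$ invert the following functors:
\begin{enumerate}
\item $i_*:\D(\sZ)\to\D_\sZ(\sX)$, for a closed immersion $i$ of smooth stacks;
\item $q^*:\D(S\times BL)\to\D(B_SG)$, for $G=L_S\ltimes N$ as in the definition of an elementary stack and $q$ the projection.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\phi$ for the functor and $\D(\sY)$ for its source. The compact objects on both sides carry bounded t-structures with noetherian hearts. On hearts, $\phi$ is the inclusion of a subcategory closed under subquotients. Every object of the target heart has a finite filtration with quotients in that subcategory, given by powers of the ideal in (i) and by iterated $N$-invariants in (ii). All this remains true after taking the product with a smooth affine scheme. The claim for $\Ktop$ follows from Quillen's d\'evissage, the theorem of the heart \cite{Bar}, and the vanishing of negative K-groups for noetherian hearts \cite{AGH}.

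Let $\phi^R$ be the right adjoint, and put $M=\Cofib(\id\to\phi^R\phi)$. This functor has a finite filtration with quotients $V_j[-j]\otimes-$, where $j\ge1$ and $V_j$ is a vector bundle. In (i), $V_j$ is the $j$th exterior power of the normal bundle; the filtration is adjoint to the Postnikov filtration of the kernel $\cO_{\sZ\times_\sX\sZ}$ of $i^*i_*$. In (ii), $V_j=H^j(N,\cO_S)$.

Since the image of $\phi$ generates, we can represent $\phi$ up to Morita equivalence by a dg functor $\sA\to\sB$ that is bijective on objects and injective on morphism complexes. The bimodule $\sB/\sA$ represents $M$. Filter the cyclic bar complex of $\sB$ by the number of factors allowed to lie outside $\sA$. This filtration is increasing and exhaustive. It starts with $\HH(\sA)$, and its graded pieces are $\HH(\sA\oplus M)_w$. For $w>0$ these have vanishing Tate construction, and
\[ \HH(\sA\oplus M)_w\simeq\on{Ind}_{C_w}^{S^1}\HH\bigl(\sA,(M[1])^{\otimes_\sA w}\bigr)[-1] \]
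(see e.g.\ \cite[\S4]{Ras}). The bimodule $(M[1])^{\otimes_\sA w}$ is an iterated extension of functors $V[-j]\otimes-$ with $V$ a vector bundle and $j\ge0$. Since $\sY$ is smooth, $\Delta^*\Delta_*\cO_\sY$ is bounded above. By \eqref{eq:trace}, the graded pieces are therefore bounded above uniformly in $w$. The Tate construction commutes with filtered colimits that are uniformly bounded above. Hence $\HP(\sA)\simeq\HP(\sB)$.
\end{proof}

\begin{cor}\label{cor:smooth}
If $\sX$ is a smooth stack, then $F(\sX)=0$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:elem}, $\sX$ has a finite filtration by open substacks whose reduced differences are elementary. By localization and Proposition~\ref{prop:dev}(i), we may assume that $\sX$ is elementary. Pullback to $B_SG$ followed by direct image is a nonzero finite sum of copies of the identity. Since $F$ is rational, $F(\sX)$ is a retract of $F(B_SG)$, which is $F(S\times BL)$ by Proposition~\ref{prop:dev}(ii).

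The category $\Perf(S\times BL)$ is a direct sum of copies of $\Perf(S)$, indexed by the irreducible representations of $L$. The invariant $\Ktop$ commutes with direct sums, and $\HP$ commutes with this one because $\HH(S)$ is bounded. Finally $F(S)=0$ by \cite[Prop.~4.32]{Bla}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the least dimension of a smooth atlas of $\sX_{\le0}$, starting from the empty stack. By Theorem~\ref{thm:nil} we may assume that $\sX$ is classical and reduced.

Functorial resolution of singularities \cite[\S5.1]{Tem} gives a sequence of blow-ups $\sX'\to\sX$ with $\sX'$ smooth and all centres lying over the singular locus. The composite is a single blow-up in a nowhere dense closed substack $\sZ$. Indeed, if $f$ blows up an ideal $I$ and is followed by the blow-up of $J$, then the composite blows up $I\cdot f_*(I^nJ)$ for $n\gg0$.

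Both $\sZ$ and the exceptional divisor $D$ have atlases of smaller dimension, so $F(\sZ)=F(D)=0$. Corollary~\ref{cor:smooth} gives $F(\sX')=0$. Hence $F(\sX)=0$ by Theorem~\ref{thm:blow}.
\end{proof}

\appendix
\section{A stack with non-affine stabilizers}

We prove Theorem~\ref{thm:counter}. Let $\sX=BA\times\Spec\bC[v]$. We have $\RG(BA,\cO)=\bC[u]$ with $u$ in degree $-2$, so
\[ R:=\RG(\sX,\cO)\simeq\varprojlim_n\bC[u,v]/(v^n)\simeq R_0[u,v]/(uv-t),\qquad R_0=\bC[[t]], \]
with zero differential. The power series appear because $BA$ has infinite cohomological dimension.

\begin{lem}\label{lem:R}
There is an equivalence $\Perf(\sX)\simeq\Perf(R)$.
\end{lem}

\begin{proof}
We must show that $\cO$ generates $\Perf(\sX)$ as a thick subcategory. This holds on $BA$, since all representations of $A$ are trivial. Let $M\in\Perf(\sX)$ and $N=\RG(\sX,M)$. Then $N$ is $v$-complete, and $N/v=\RG(BA,M|_{BA})$ is perfect over $\bC[u]$. By Nakayama's lemma for complete modules, $\pi_*N$ is finitely generated over $\pi_*R$. This ring is regular and noetherian of finite dimension, so $N$ is perfect. The counit $N\otimes_R\cO\to M$ is a map of perfect complexes that is invertible on $BA$. It is therefore invertible.
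\end{proof}

\begin{lem}\label{lem:series}
We have $F(R_0)\ne0$.
\end{lem}

\begin{proof}
By N\'eron--Popescu desingularization, $R_0$ is a filtered colimit of smooth $\bC$-domains $R_\lambda$. The Hochschild--Kostant--Rosenberg theorem gives $\HP_0(R_0)=\prod_iH^{2i}(\Omega^\bullet_{R_0/\bC})$, with uncompleted K\"ahler differentials. Since $\Ktop$ commutes with filtered colimits, every class in the image of the Chern character comes from some $R_\lambda$, and so has only finitely many nonzero components. It suffices to show that $H^n(\Omega^\bullet_{R_0/\bC})\ne0$ for every $n$.

Choose algebraically independent units $z_1,\dots,z_n\in R_0$, and put $\omega=\bigwedge_i dz_i/z_i$. For large $\lambda$ the $z_i$ define a dominant morphism $\Spec R_\lambda\to\mathbf{G}_m^n$. The class of $\omega$ is nonzero on every dense open subset of $\mathbf{G}_m^n$, as one sees by integrating over a compact torus $|z_i|=r_i$ contained in it. Some locally closed subscheme of $\Spec R_\lambda$ is a finite \'etale cover of such an open subset. Taking traces shows that $\omega$ is not exact over any $R_\lambda$, hence not over $R_0$.
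\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $\Lambda=\Hom_{\bC[v]}(\bC,\bC)$, an exterior algebra on one generator. The map $\bC[u,v]\to R$ is invertible modulo $v$, so the perfect $R$-modules killed by inverting $v$ form the category $\Perf(\bC[u]\otimes\Lambda)$. On this category $F$ vanishes by $\bA^1$-invariance. Lemma~\ref{lem:R} and localization give
\[ F(\sX)\simeq F(R[v^{-1}])=F(R_0[v^{\pm1}]). \]
Now consider the localization triangle
\[ F(R_0\otimes\Lambda)\to F(R_0[v])\to F(R_0[v^{\pm1}]). \]
By $\bA^1$-invariance its first two terms are $F(R_0)$. The map between them is induced by $M\mapsto M\otimes\Cofib(v:\bC[v][2]\to\bC[v])$, so it is null by additivity. Thus $F(R_0)$ is a retract of $F(\sX)$, which is nonzero by Lemma~\ref{lem:series}.
\end{proof}

\end{document}
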